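\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Uniqueness for the primitive equations]
{Uniqueness of weak solutions to the viscous primitive equations with 2-D finite energy data or 3-D critical data}
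\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 2-D viscous primitive equations, in a periodic layer with stress-free boundaries, have exactly one weak solution for every initial velocity of finite energy. No energy inequality is assumed. In three dimensions we obtain the same conclusion for arbitrarily large data in the critical space $L^{3,2}\cap L^4_xL^2_z$. This space contains $H^{\frac12}$ and $L^4$, and hence every bounded velocity. The proof combines a dyadic decomposition of the data, propagated by the linear system with frozen drift, with a maximum principle for the vertical primitive of the difference of two solutions.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the uniqueness of weak solutions to the viscous primitive equations in the layer $\Omega=\T^2\times(0,1)$, where $\T=\R/\Z$:
\begin{equation}\label{PE}
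\begin{cases}
\p_tu+u\cdot\na_xu+w\,\p_zu-\Delta u+fu^\perp+\na_xp=0\quad\text{in }\R^+\times\Omega,\\
\p_zp=0,\qquad \dv_xu+\p_zw=0,\\
(\p_zu,w)|_{z=0,1}=0,\\
u|_{t=0}=u_0.
\end{cases}
\end{equation}
Here $x\in\T^2$ and $z\in(0,1)$ are the horizontal and vertical variables, $u=(u_1,u_2)$ and $w$ are the horizontal and vertical velocities, $p$ is the pressure, $f\in\R$ is the Coriolis parameter, and $u^\perp=(-u_2,u_1)$. We write
\[
\bu=(u,w),\qquad w=-\int_0^z\dv_xu\,dz',\qquad \bar u=\int_0^1u\,dz.
\]
The boundary conditions on $w$ amount to $\dv_x\bar u=0$. A field is called \emph{two-dimensional} if it does not depend on $x_2$. The 2-D primitive equations are the restriction of \eqref{PE} to such fields. They include the 2-D hydrostatic Navier-Stokes equations, for which $f=0$ and $u_2=0$.

Apart from the boundary and the rotation, \eqref{PE} is invariant under the scaling
\begin{equation}\label{scaling}
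u(t,x,z)\longmapsto\ell\,u(\ell^2t,\ell x,\ell z),\qquad \ell>0.
\end{equation}
Norms preserved by \eqref{scaling} are called critical. Examples are $L^2$ in two dimensions, and $\dot H^{\frac12}$, $L^4_xL^2_z$ and the Lorentz space $L^{3,2}$ in three dimensions.

Lions, Temam and Wang \cite{LTW} constructed global weak solutions of the primitive equations for data of finite energy. Cao and Titi \cite{CT} proved that the 3-D system is globally well-posed in $H^1$; see also \cite{Ko,KZ}. The uniqueness of weak solutions has remained open, even in two dimensions (see \cite{Ju2,LT,LT2}). This is in contrast with the 2-D Navier-Stokes equations. The reason is that $w$ has one horizontal derivative less than $u$, so that the energy does not control the term $w\,\p_zu$ in the equation for the difference of two solutions.

In two dimensions, Bresch, Guill\'en-Gonz\'alez, Masmoudi and Rodr\'iguez-Bellido \cite{BGMR} proved uniqueness when in addition $\p_zu_0\in L^2$. Other classes of data with partial regularity were treated by Ju \cite{Ju2}.

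In three dimensions, data with one vertical derivative were considered by Tachim Medjo \cite{TM} and Ju \cite{Ju1}. Kukavica, Pei, Rusin and Ziane \cite{KPRZ} obtained uniqueness for continuous data. Li and Titi \cite{LT}, whose setting is the one adopted here, allowed small $L^\infty$ perturbations of data with $u_0\in L^6$ and $\p_zu_0\in L^2$. Giga, Gries, Hieber, Hussein and Kashiwabara \cite{GGHHK} constructed unique strong solutions for small $L^\infty_xL^1_z$ perturbations of data which are uniformly continuous in $x$ with values in $L^1_z$. None of these results covers all bounded data.

Our starting point comes from the theory of inhomogeneous fluids. In their work on the density-dependent MHD system, Abidi, Gui and Zhang \cite{AGZ} develop a scheme introduced by Zhang \cite{Z}; see also \cite{D,HSWZ}. They freeze the solution in the coefficients, cut the data into dyadic blocks, and propagate each block by the resulting linear system. Each block obeys one time-weighted estimate below the critical scaling and one above it. Summation then gives endpoint bounds, such as $u\in L^2_T(L^\infty)$, although the coefficients are rough. We apply this scheme to \eqref{PE}, where the rough coefficient is $w$.

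Let
\[
\cH=\{U\in L^2(\Omega;\R^2):\ \dv_x\bar U=0\},\qquad \cE_T=L^\infty(0,T;\cH)\cap L^2(0,T;H^1).
\]

\begin{defi}\label{def-weak}
Let $u_0\in\cH$. A weak solution of \eqref{PE} is a field $u$ which belongs to $\cE_T$ for all $T>0$ and satisfies
\[
\int_0^\infty\!\!\int_\Omega\bigl(-u\cdot\p_t\varphi+(\bu\cdot\na u+fu^\perp)\cdot\varphi+\na u:\na\varphi\bigr)=\int_\Omega u_0\cdot\varphi(0)
\]
for all $\varphi\in C_c^\infty([0,\infty)\times\overline\Omega;\R^2)$ with $\dv_x\bar\varphi=0$.
\end{defi}

We consider two situations, indexed by the dimension $d$:
\begin{itemize}
\item[$(H_2)$] $u_0\in\cH$, and both the data and the solutions are two-dimensional;
\item[$(H_3)$] $u_0\in\cH\cap L^{3,2}(\Omega)\cap L^4_xL^2_z$.
\end{itemize}
Since $L^{2,2}=L^2$, we have $u_0\in L^{d,2}$ in both cases. Our first theorem gives critical bounds for arbitrary weak solutions.

\begin{thm}\label{thm1}
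Every weak solution of \eqref{PE} belongs to $C([0,\infty);L^2)$, is smooth for $t>0$, and satisfies
\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2+2\int_0^t\|\na u\|_{L^2}^2\,ds=\|u_0\|_{L^2}^2\qquad\text{for all }t\ge0.
\end{equation}
If $(H_2)$ or $(H_3)$ holds, then moreover
\begin{equation}\label{critical}
\begin{split}
&u\in L^2(0,1;L^\infty)\cap L^4(0,1;L^\infty_xL^2_z),\\
&\lim_{t\to0}\bigl(t^{\frac12}\|u(t)\|_{L^\infty}+t^{\frac14}\|u(t)\|_{L^\infty_xL^2_z}\bigr)=0.
\end{split}
\end{equation}
\end{thm}

Smoothness for $t>0$ is known for weak solutions that satisfy the energy inequality from almost every time; see \cite{LT}. The bounds \eqref{critical} lead to our main result.

\begin{thm}\label{thm2}
{\rm (i)} For every two-dimensional $u_0\in\cH$, the system \eqref{PE} has exactly one two-dimensional weak solution $u$.

{\rm (ii)} For every $u_0\in\cH\cap L^{3,2}\cap L^4_xL^2_z$, the system \eqref{PE} has exactly one weak solution $u$. This applies in particular to every $u_0\in\cH$ which belongs to $H^{\frac12}(\Omega)+L^4(\Omega)$.

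In both cases, let $u^n$ be weak solutions, two-dimensional in case {\rm (i)}, whose data converge to $u_0$ in $L^2$. Then $u^n\to u$ in $C([0,T];L^2)\cap L^2(0,T;H^1)$ for all $T>0$.
\end{thm}

\begin{rmk}
Part (i) settles the uniqueness problem for the 2-D system \eqref{PE}. Part (ii) covers continuous data and the data of \cite{LT}, and removes the smallness of the bounded perturbation required there. Its class of data does not contain those of \cite{GGHHK,Ju1}, and is not contained in them. We do not decide uniqueness for general 3-D data in $L^2$. Nor do we treat no-slip boundaries or the coupling with temperature.
\end{rmk}

\begin{rmk}
Since the energy gives no control on $\na_x w$, we do not try to propagate derivatives by the frozen system. Unlike \cite{AGZ}, we therefore cut the data according to its size rather than its frequency. A splitting of the data into two pieces was already used for \eqref{PE} in \cite{KPRZ,LT}.

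The bounds \eqref{critical} do not close the energy estimate for the difference $v$ of two solutions, because of the term $\p_z(\omega u)$, where $\omega$ is the difference of the vertical velocities. We write $\omega=-\dv_x\psi$, where $\psi$ is the vertical primitive of $v-\bar v$. The equation for $\psi$ contains no pressure, and $|\psi|^2$ can be compared with functions independent of $z$, which do not feel the drift $w$. This bounds $\psi$ in $L^\infty$. We then use $|u|^2$, which is transported by the same drift, as a weight in the energy estimate for $\psi$. This bounds exactly the product $\omega u$.
\end{rmk}

Section \ref{sec2} contains the {\it a priori} estimates. Theorem \ref{thm1} is proved in Section \ref{sec3}, and Theorem \ref{thm2} in Section \ref{sec4}. The appendix collects some elementary tools and the existence results that we quote.

\medskip
We use the following notation. The operators $\na$ and $\Delta$ act in all the space variables. We set $(a\otimes b)_{ij}=a_ib_j$ and $(\dv_xA)_j=\p_iA_{ij}$, with summation over $i=1,2$. The norm of $L^p_xL^q_z$ is $\bigl\|\|U\|_{L^q(0,1)}\bigr\|_{L^p(\T^2)}$. We put
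\begin{gather*}
\PP U=U-\na_x\Delta_x^{-1}\dv_x\bar U,\qquad \Pi(A)=(-\Delta_x)^{-1}\p_i\p_j\bar A_{ij},\\
\cC U=f\Bigl(U-\bar U+\int_\Omega U\Bigr)^\perp.
\end{gather*}
Thus $\PP$ is the orthogonal projector onto $\cH$, and it is bounded on $L^p$ for $1<p<\infty$. The operator $\cC$ is bounded on every $L^p$ and is skew-symmetric on $L^2$. Finally, $a\lesssim b$ means $a\le Cb$. In Subsection \ref{sec21} the constant may depend on $f$, on the exponents involved and on $\|u_0\|_{L^d}$. Elsewhere it depends only on $f$.

\section{{\it A priori} estimates}\label{sec2}

Let $u,U\in\cH\cap H^1$. Then $\overline{\bu\cdot\na U}=\dv_x\overline{u\otimes U}$, and $(\bar U-\int_\Omega U)^\perp$ is a gradient. Hence
\begin{equation}\label{proj}
\PP(\bu\cdot\na U+fU^\perp)=\bu\cdot\na U+\cC U+\na_x\Pi(u\otimes U).
\end{equation}
Taking $\PP\varphi$ as a test function in Definition \ref{def-weak}, we see that a weak solution satisfies
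\begin{equation}\label{PE2}
\p_tu+\bu\cdot\na u-\Delta u+\cC u+\na_x\Pi(u\otimes u)=0,\qquad \p_zu|_{z=0,1}=0,
\end{equation}
in the weak sense, now for all $\varphi\in C_c^\infty([0,\infty)\times\overline\Omega;\R^2)$.

We call a weak solution \emph{regular} if it belongs to $C([0,\infty);L^2)$, satisfies \eqref{energy}, and has an even $2$-periodic extension in $z$ which is $C^\infty$ for $t>0$. In this section $u$ is a regular solution and $(H_2)$ or $(H_3)$ holds. By \eqref{energy} and \eqref{A1},
\begin{equation}\label{L4}
\int_0^1\|u\|_{L^4_xL^2_z}^4\,dt\le C\|u_0\|_{L^2}^4.
\end{equation}

\subsection{The linear system with frozen drift}\label{sec21}

For $0<s<1$ and $a\in L^2$, consider
\begin{equation}\label{lin}
\begin{cases}
\p_tU+\bu\cdot\na U-\Delta U+\cC U+\na_xP=0,\qquad P=\Pi(u\otimes U),\\
\p_zU|_{z=0,1}=0,\qquad U|_{t=s}=\PP a.
\end{cases}
\end{equation}
When $d=2$, all the fields in this subsection are two-dimensional. The coefficients are smooth on $[s,1]$. So \eqref{lin} has a unique solution $U(t)=S(t,s)a$ with values in $\cH$, and $S(t,s)$ is a contraction of $L^2$. Since $u(t)=S(t,s)u(s)$, we have
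\begin{equation}\label{limit}
\|u(t)-S(t,s)u_0\|_{L^2}\le\|u(s)-u_0\|_{L^2}\longrightarrow0\qquad\text{as }s\to0.
\end{equation}
It is therefore enough to estimate $S(t,s)$ uniformly in $s$. In the next two lemmas we may assume, by density, that the even extension of $a$ is smooth. Then $U$ is smooth.

\begin{lem}\label{lem-pq}
For $1<p\le q<\infty$ and $0<s<t\le1$,
\begin{equation}\label{pq}
\|S(t,s)a\|_{L^q}\lesssim(t-s)^{-\frac d2\left(\frac1p-\frac1q\right)}\|a\|_{L^p}.
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1.} The case $p=q\ge2$.

Let $W=|U|^{q/2}$. We multiply \eqref{lin} by $|U|^{q-2}U$ and integrate. The transport term vanishes, and
\[
\frac1q\frac d{dt}\|W\|_{L^2}^2+\int_\Omega|U|^{q-2}|\na U|^2\lesssim\int_\Omega|P||U|^{q-2}|\na U|+\|W\|_{L^2}^2.
\]
As in \cite{CT}, we use that $P$ does not depend on $z$. Let $\frac1m=\frac14+\frac1{2q}$. Since $\|U\|_{L^2_z}\le\|W\|_{L^2_z}^{2/q}$, the boundedness of the Riesz transforms gives
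\[
\|P\|_{L^m(\T^2)}\lesssim\|u\|_{L^4_xL^2_z}\|W\|_{L^4_xL^2_z}^{2/q}.
\]
H\"older's inequality, first in $z$ and then in $x$, and \eqref{A1} yield
\[
\int_\Omega P^2|U|^{q-2}\le\|P\|_{L^m}^2\|W\|_{L^4_xL^2_z}^{2-\frac4q}\lesssim\|u\|_{L^4_xL^2_z}^2\|W\|_{L^2}\|W\|_{H^1}.
\]
By Young's inequality we conclude that, for some $c>0$,
\begin{equation}\label{Wineq}
\frac d{dt}\|W\|_{L^2}^2+c\|W\|_{H^1}^2\le C\bigl(1+\|u\|_{L^4_xL^2_z}^4\bigr)\|W\|_{L^2}^2.
\end{equation}
Gronwall's lemma and \eqref{L4} give \eqref{pq} in this case.

\smallskip\noindent
{\bf Step 2.} The case $2\le p\le q$.

We follow Nash \cite{N}. Let $q\ge4$. By Step 1, $\|W\|_{L^1}\lesssim M:=\|a\|_{L^{q/2}}^{q/2}$. By \eqref{Wineq} and \eqref{Nash}, the function
\[
y(t)=\|W(t)\|_{L^2}^2\exp\Bigl(-C\int_s^t\bigl(1+\|u\|^4_{L^4_xL^2_z}\bigr)dt'\Bigr)
\]
satisfies $y'+c'M^{-4/d}y^{1+2/d}\le0$ with $c'>0$. Hence $y(t)\lesssim M^2(t-s)^{-d/2}$, which is \eqref{pq} for $p=q/2$. Iterating and using H\"older's inequality, we obtain \eqref{pq} for $2\le p\le q<\infty$.

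\smallskip\noindent
{\bf Step 3.} The case $p<2$.

The operator \eqref{proj} is skew-symmetric on $\cH$. So the adjoint of $S(t,s)$ is the propagator of \eqref{lin} with $u$ replaced by $-u(t+s-\cdot)$ and $f$ by $-f$. Steps 1 and 2 did not use the equation of $u$, and they apply to this system. By duality, \eqref{pq} holds for $1<p\le q\le2$. For $p<2<q$ we compose the estimates from $L^p$ to $L^2$ and from $L^2$ to $L^q$.
\end{proof}

\begin{lem}\label{lem-inf}
For $1<p\le4$, $0<t\le1$ and $0<s\le t/4$,
\[
\|S(t,s)a\|_{L^\infty}\lesssim t^{-\frac d{2p}}\|a\|_{L^p}.
\]
\end{lem}

\begin{proof}
Since $u_0\in L^d$, Lemma \ref{lem-pq} and \eqref{limit} give $\|u(t')\|_{L^8}\lesssim t^{-\frac12+\frac d{16}}$ for $t'\in[t/2,t]$. Normalize $\|a\|_{L^p}=1$. On $[t/2,t]$ we then have
\begin{equation}\label{UP}
\|U\|_{L^4}\lesssim t^{-\frac d{2p}+\frac d8},\qquad
\|P\|_{L^4}\lesssim\|u\|_{L^8}\|U\|_{L^8}\lesssim t^{-\frac12-\frac d{2p}+\frac d8}.
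\end{equation}

For $0\le\sigma\le t/2$, let $\Gamma(\sigma)$ solve the scalar problem
\[
\p_\sigma\Gamma-\bu(t-\sigma)\cdot\na\Gamma-\Delta\Gamma=0,\qquad\p_z\Gamma|_{z=0,1}=0,
\]
where $\Gamma(0)$ is positive, has integral one, and has a smooth even extension. Positivity and mass are preserved. The energy identity and \eqref{Nash} give $\|\Gamma(\sigma)\|_{L^2}\lesssim\sigma^{-d/4}$, and so $\|\Gamma(\sigma)\|_{L^{4/3}}\lesssim\sigma^{-d/8}$. Furthermore,
\[
\frac d{d\sigma}\int_\Omega\Gamma^{\frac43}=-\frac49\|\Gamma^{-\frac13}\na\Gamma\|_{L^2}^2,\qquad
\|\na\Gamma\|_{L^{4/3}}\le\|\Gamma^{-\frac13}\na\Gamma\|_{L^2}\|\Gamma\|_{L^{4/3}}^{\frac13}.
\]
It follows that $\int_\sigma^{2\sigma}\|\na\Gamma\|_{L^{4/3}}\,d\sigma'\lesssim\sigma^{\frac12-\frac d8}$. As $d<4$, we can sum over dyadic intervals:
\begin{equation}\label{Gamma}
\int_0^{t/2}\|\na\Gamma\|_{L^{4/3}}\,d\sigma\lesssim t^{\frac12-\frac d8}.
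\end{equation}
Testing \eqref{lin} with $\Gamma$, we find
\[
\int_\Omega U(t)\Gamma(0)=\int_\Omega U(\tfrac t2)\Gamma(\tfrac t2)+\int_0^{t/2}\!\!\int_\Omega\bigl(P(t-\sigma)\na_x\Gamma(\sigma)-\cC U(t-\sigma)\Gamma(\sigma)\bigr).
\]
By \eqref{UP} and \eqref{Gamma}, the right-hand side is $O(t^{-\frac d{2p}})$, uniformly in $\Gamma(0)$. This proves the lemma.
\end{proof}

We can now sum over the blocks of the data, in the manner of \cite{AGZ,Z}.

\begin{prop}\label{prop-inf}
One has $\|u\|_{L^2(0,1;L^\infty)}\lesssim\|u_0\|_{L^{d,2}}$, and $t^{\frac12}\|u(t)\|_{L^\infty}\to0$ as $t\to0$.
\end{prop}

\begin{proof}
Lemma \ref{lem-Lor} provides a decomposition
\[
u_0=\sum_{j\ge0}a_j,\qquad\|a_j\|_{L^p}\le c_j2^{j\left(1-\frac dp\right)},\qquad\|(c_j)\|_{\ell^2}\lesssim\|u_0\|_{L^{d,2}}.
\]
The blocks are two-dimensional if $u_0$ is. For $s\le t/4$, Lemma \ref{lem-inf} gives
\[
t^{\frac12}\|S(t,s)a_j\|_{L^\infty}\lesssim c_j\bigl(2^j\sqrt t\bigr)^{1-\frac dp}.
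\]
We take $p=4$ if $2^j\sqrt t\le1$, and $p=\frac32$ otherwise. The exponent is at least $\frac14$ in the first case and at most $-\frac13$ in the second. Summing over $j$ and using \eqref{limit}, we obtain
\[
t^{\frac12}\|u(t)\|_{L^\infty}\lesssim\tilde c_k:=\sum_{j\ge0}2^{-\frac{|j-k|}4}c_j\qquad\text{for }4^{-k-1}<t\le4^{-k},\quad k\ge0.
\]
Since $\|(\tilde c_k)\|_{\ell^2}\lesssim\|(c_j)\|_{\ell^2}$, both assertions follow.
\end{proof}

The same summation, applied with $d=2$ to the heat flow on $\T^2$, gives the classical bound
\begin{equation}\label{heat}
\|e^{t\Delta_x}g\|_{L^2(0,1;L^\infty(\T^2))}\le C\|g\|_{L^2(\T^2)}.
\end{equation}

\subsection{Energy estimates in vertical columns}

We now localize the energy in $x$ only, so that $w$ produces no flux. This is a horizontal version of the uniformly local energy method; see \cite{LR}. We regard all functions as periodic in $x\in\R^2$. Integrals written without a domain are taken over $\R^2\times(0,1)$. Let $D(x_0,r)$ be the disc of center $x_0$ and radius $r$, and set
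\[
[U]_r^2=\sup_{x_0\in\R^2}\frac1{r^2}\int_{D(x_0,r)\times(0,1)}|U|^2.
\]
Averaging over $x_0$ shows that $\|U\|_{L^2(\Omega)}\le[U]_r$. Hence $[\cC U]_r\lesssim[U]_r$.

Given $\tau\in(0,1]$ and $x_0\in\R^2$, we always write, for $0\le s<\tau$,
\begin{equation}\label{K}
r=\sqrt{\tau-s},\qquad K(s,x)=\frac1{4\pi r^2}\,e^{-\frac{|x-x_0|^2}{4r^2}}.
\end{equation}
Let $\cL=\p_t+\bu\cdot\na-\Delta$. Since $\p_sK+\Delta_xK=0$, every smooth $F$ with $\p_zF|_{z=0,1}=0$ satisfies
\begin{equation}\label{KF}
\frac d{ds}\int KF=\int K\,\cL F+\int F\,u\cdot\na_xK.
\end{equation}
We define a norm $\cN_\tau$ by
\[
\cN_\tau(U)^2=\sup_{0<s<\tau}[U(s)]_{\sqrt{\tau-s}}^2+\sup_{x_0}\int_0^\tau\!\!\int K|\na U|^2.
\]
It is finite if $U\in\cE_1$ is smooth for $t>0$. In that case, letting $s\to\tau$ gives
\begin{equation}\label{point}
\|U(\tau)\|_{L^\infty_xL^2_z}\le\cN_\tau(U).
\end{equation}
For a function $b(t)\ge1$ we put
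\[
\beta_b(T)=\int_0^Tb^2\,dt+\sup_{0<t\le T}t^{\frac12}b(t).
\]
Since $\int_0^\tau s^{-\frac12}(\tau-s)^{-\frac12}ds=\pi$, we have
\begin{equation}\label{beta}
\int_0^\tau\Bigl(b^2+\frac br\Bigr)ds\le\pi\beta_b(T)\qquad\text{for }\tau\le T.
\end{equation}

\begin{lem}\label{lem-col}
There is $\beta_0\in(0,1)$, depending only on $f$, with the following property. Let $U\in\cE_1\cap C([0,1];L^2)$ and $A,H,J$ be smooth for $t>0$, and suppose that
\[
\cL U+\cC U+\na_x\Pi(A)=\dv_xH+\p_zJ,\qquad(\p_zU,J)|_{z=0,1}=0.
\]
Assume that $|u|\le b$, $|A|\le b|U|$ and $|H|\le b|U|$, where $b=b(t)\ge1$ and $\beta_b(T)\le\beta_0$. Then, for $0<\tau\le T$,
\[
\cN_\tau(U)^2\lesssim[U(0)]_{\sqrt\tau}^2+\sup_{x_0}\int_0^\tau\!\!\int K|J|^2.
\]
\end{lem}

\begin{proof}
We apply \eqref{KF} to $F=|U|^2$. As $\dv_x\bar U=0$, we have for any constant $c$
\begin{align*}
\frac d{ds}\int K|U|^2+2\int K|\na U|^2
={}&\int\bigl(|U|^2u+2(\Pi(A)-c)U\bigr)\cdot\na_xK-2\int K\,\cC U\cdot U\\
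&-2\int H:\na_x(KU)-2\int KJ\cdot\p_zU.
\end{align*}
At each time we choose $c$ as in Lemma \ref{lem-press}. By that lemma and Young's inequality, the right-hand side is at most
\[
\int K|\na U|^2+C\Bigl(b^2+\frac br\Bigr)[U]_r^2+C\int K|J|^2.
\]
We integrate in time, take the supremum over $x_0$, and use \eqref{beta} and \eqref{Gauss}. This gives
\[
\cN_\tau(U)^2\le C[U(0)]^2_{\sqrt\tau}+C\beta_b(T)\cN_\tau(U)^2+C\sup_{x_0}\int_0^\tau\!\!\int K|J|^2.
\]
Since $\cN_\tau(U)$ is finite, the second term can be absorbed when $\beta_0$ is small.
\end{proof}

\begin{prop}\label{prop-col}
One has $\tau^{\frac14}\cN_\tau(u)\to0$ as $\tau\to0$, and $u\in L^4(0,1;L^\infty_xL^2_z)$.
\end{prop}

\begin{proof}
Let $b=1+\|u\|_{L^\infty}$. By Proposition \ref{prop-inf}, $\beta_b(T)\to0$ as $T\to0$. Lemma \ref{lem-col}, applied to \eqref{PE2}, shows that
\begin{equation}\label{Nu}
\cN_\tau(u)\lesssim[u_0]_{\sqrt\tau}\qquad\text{for all small }\tau.
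\end{equation}
Let $e_0(x)=\int_0^1|u_0|^2dz$. Under $(H_2)$ we have $e_0\in L^1(\T)$ and
\[
r[u_0]_r^2\le2\sup_{y\in\R}\int_{y-r}^{y+r}e_0\,dx_1.
\]
Under $(H_3)$ we have $e_0\in L^2(\T^2)$ and
\[
r[u_0]_r^2\le\sqrt\pi\,\sup_{x_0}\|e_0\|_{L^2(D(x_0,r))}.
\]
Both bounds tend to zero with $r$. This proves the first assertion.

Under $(H_2)$, the second assertion follows from \eqref{energy} and \eqref{A2}. Under $(H_3)$, we deduce from \eqref{point}, \eqref{Nu} and \eqref{Gauss} that
\[
\|u(\tau)\|^2_{L^\infty_xL^2_z}\lesssim\|e^{\tau\Delta_x}e_0\|_{L^\infty}\qquad\text{for all small }\tau.
\]
The right-hand side is square integrable by \eqref{heat}, and $u$ is smooth for $t>0$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

It remains to show that every weak solution is regular. We first prove the energy equality by renormalization, as is done for scalar parabolic equations with a square integrable drift in \cite{LL}. This is possible because the pressure is square integrable: by \eqref{A1},
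\begin{equation}\label{PL2}
\Pi(u\otimes u)\in L^2((0,T)\times\T^2)\qquad\text{for all }u\in\cE_T.
\end{equation}

\begin{lem}\label{lem-en}
Let $u,U\in\cE_T$, $U_0\in\cH$ and $P\in L^2((0,T)\times\T^2)$. Let $h$ and $|h||U|$ be integrable on $(0,T)\times\Omega$. Suppose that
\[
\p_tU+\bu\cdot\na U-\Delta U+\na_xP=h,\qquad\p_zU|_{z=0,1}=0,\qquad U|_{t=0}=U_0
\]
holds in the weak sense, for all test functions in $C_c^\infty([0,T)\times\overline\Omega;\R^2)$. Then $U\in C([0,T];L^2)$ and
\[
\|U(t)\|_{L^2}^2+2\int_0^t\|\na U\|_{L^2}^2\,ds=\|U_0\|_{L^2}^2+2\int_0^t\!\!\int_\Omega h\cdot U.
\]
\end{lem}

\begin{proof}
Both $\bu$ and $\na U$ are square integrable, so $\bu\cdot\na U$ is integrable. The equation then shows that $U$ is weakly continuous in $L^2$, after modification on a null set of times.

We extend each term of the equation evenly in $z$ and mollify in space. The mollified field $U^\varepsilon$ is absolutely continuous in time. For $M>0$ let $B(y)=M^2\log\cosh(y/M)$, so that
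\[
|B'(y)|\le\min(M,|y|),\qquad0<B''\le1.
\]
We multiply the $i$-th mollified equation by $B'(U_i^\varepsilon)$, integrate, and let $\varepsilon\to0$. The functions $(\bu\cdot\na U_i)^\varepsilon$ converge in $L^1$, while $B'(U_i^\varepsilon)$ is bounded and converges in measure. So the transport term tends to $\int_0^t\int_\Omega\bu\cdot\na B(U_i)$. This vanishes, since $B(U_i)\in L^2(0,T;H^1)$ and $\bu$ is divergence free and tangent to the boundary. We obtain, for $i=1,2$ and every $t$,
\begin{align*}
\int_\Omega B(U_i(t))&+\int_0^t\!\!\int_\Omega B''(U_i)|\na U_i|^2\\
&=\int_\Omega B(U_{0,i})+\int_0^t\!\!\int_\Omega\bigl(PB''(U_i)\p_iU_i+h_iB'(U_i)\bigr).
\end{align*}
Now we let $M\to\infty$, by dominated convergence, and sum over $i$. The pressure term becomes $\int_0^t\int_{\T^2}P\dv_x\bar U=0$, which proves the identity. The identity shows that $\|U(t)\|_{L^2}$ is continuous. Hence $U$ is strongly continuous.
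\end{proof}

By \eqref{PE2}, \eqref{PL2} and Lemma \ref{lem-en} with $h=-\cC u$, every weak solution is continuous in $L^2$ and satisfies \eqref{energy}. In particular, $u(s+\cdot)$ is a weak solution with datum $u(s)$ for every $s\ge0$.

\begin{lem}\label{lem-ws}
If $u_0\in\cH\cap H^1$, every weak solution $u$ with datum $u_0$ coincides with the strong solution $u^*$ of Theorem \ref{thm-known}.
\end{lem}

\begin{proof}
Let $v=u-u^*$ and $\bv=\bu-\bu^*$. Then
\[
\p_tv+\bu\cdot\na v-\Delta v+\na_x\Pi(u\otimes u-u^*\otimes u^*)=-\cC v-\bv\cdot\na u^*.
\]
By \eqref{A1} and Young's inequality,
\begin{align*}
\int_\Omega|\bv||\na u^*||v|&\le\|\bv\|_{L^2_xL^\infty_z}\|\na u^*\|_{L^4_xL^2_z}\|v\|_{L^4_xL^2_z}\\
&\le\|v\|_{H^1}^2+C\|u^*\|_{H^1}^2\|u^*\|_{H^2}^2\|v\|_{L^2}^2.
\end{align*}
This is integrable in time, so Lemma \ref{lem-en} applies. Gronwall's lemma gives $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
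We have $u(s)\in H^1$ for almost every $s>0$. By Lemma \ref{lem-ws} and Theorem \ref{thm-known}, the even extension of $u$ is smooth for $t>s$. Hence $u$ is regular. The assertions \eqref{critical} follow from Propositions \ref{prop-inf} and \ref{prop-col} and from \eqref{point}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

Existence is contained in Theorem \ref{thm-known}. Let $u$ and $u'$ be two weak solutions with the same datum, under $(H_2)$ or $(H_3)$. Both are regular, by Section \ref{sec3}. We set
\begin{gather*}
v=u-u',\qquad\omega=w-w',\qquad A=u\otimes u-u'\otimes u',\\
b=1+\|u\|_{L^\infty}+\|u'\|_{L^\infty}.
\end{gather*}
Then $|A|\le b|v|$. For $T\in(0,1]$, define
\begin{gather*}
\eta=\sup_{0<\tau\le T}\tau^{\frac14}\bigl(\cN_\tau(u)+\cN_\tau(u')\bigr)+\|u\|_{L^4(0,T;L^\infty_xL^2_z)},\\
Y=\sup_{0<\tau\le T}\tau^{\frac14}\cN_\tau(v).
\end{gather*}
By Propositions \ref{prop-inf} and \ref{prop-col}, both $\beta_b(T)$ and $\eta$ tend to zero with $T$. From now on, $T$ is so small that $\beta_b(T)\le\beta_0$ and $\eta\le1$. Note that $Y\le\eta$.

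Subtracting the equations \eqref{PE2}, we obtain
\begin{equation}\label{v1}
\p_tv+\bu'\cdot\na v-\Delta v+\cC v+\na_x\Pi(A)=-\dv_x(v\otimes u)-\p_z(\omega u).
\end{equation}
In conservative form, the same equation reads
\begin{equation}\label{v2}
\p_tv+\dv_xA+\p_z(wv+\omega u')-\Delta v+\cC v+\na_x\Pi(A)=0.
\end{equation}
Let $\cI F=\int_0^z(F-\bar F)\,dz'$ and $\psi=\cI v$. Since $\dv_x\bar v=0$,
\begin{equation}\label{psi0}
\psi|_{z=0,1}=0,\qquad\p_z\psi=v-\bar v,\qquad\omega=-\dv_x\psi,\qquad|\psi|\le\|v\|_{L^2_z}.
\end{equation}
The operator $\cI$ annihilates functions independent of $z$. Moreover $\cI\p_zG=G$ whenever $G|_{z=0,1}=0$, and this applies to $G=wv+\omega u'$ and to $G=\p_zv$. Applying $\cI$ to \eqref{v2}, we therefore get
\begin{equation}\label{psi}
\p_t\psi+w\,\p_z\psi-\Delta\psi+f\psi^\perp=u'\dv_x\psi-\cI\dv_xA-w\bar v.
\end{equation}
The last two terms are bounded by a function which does not depend on $z$:
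\begin{equation}\label{g}
\begin{split}
|\cI\dv_xA|+|w\bar v|\le g(t,x):={}&C\|(\na u,\na u')\|_{L^2_z}\|v\|_{L^2_z}\\
&+C\|(u,u')\|_{L^2_z}\|\na v\|_{L^2_z}.
\end{split}
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{Gauss}, for $0<s<\tau\le T$,
\[
\int Kg\lesssim\cN_\tau(v)\Bigl(\int K|(\na u,\na u')|^2\Bigr)^{\frac12}+\bigl(\cN_\tau(u)+\cN_\tau(u')\bigr)\Bigl(\int K|\na v|^2\Bigr)^{\frac12}.
\]
Consequently, uniformly in $x_0$,
\begin{equation}\label{Kg}
\Bigl\|\int Kg\Bigr\|_{L^2(0,\tau)}\lesssim\tau^{-\frac12}\eta Y.
\end{equation}

Let $\cL_0=\p_t+w\,\p_z-\Delta$, so that $\cL=\cL_0+u\cdot\na_x$. We multiply \eqref{psi} by $2\psi$ and observe that
\[
2|u'||\psi||\dv_x\psi|+\bigl|u\cdot\na_x|\psi|^2\bigr|\le|\na\psi|^2+2b^2|\psi|^2.
\]
This gives
\begin{equation}\label{sub}
\max\bigl(\cL_0|\psi|^2,\ \cL|\psi|^2\bigr)+|\na\psi|^2\le2b^2|\psi|^2+2g|\psi|.
\end{equation}

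\begin{lem}\label{lem-max}
One has $X:=\sup_{0<t\le T}\|\psi(t)\|_{L^\infty}\lesssim\eta Y$.
\end{lem}

\begin{proof}
Let $m(t)=\|\psi(t)\|_{L^\infty}$. By \eqref{psi0} and \eqref{point}, $m(t)\le t^{-\frac14}Y$. So $I(\tau)=\int_0^\tau m^2\,dt$ is finite.

By \eqref{sub}, the function $\Theta=\exp(-2\int_0^tb^2)\,|\psi|^2$ satisfies $\cL_0\Theta\le2mg$. It vanishes for $z=0,1$. For $\delta\in(0,T)$, let $\phi(t,x)\ge0$ solve
\[
\p_t\phi-\Delta_x\phi=2mg\quad\text{in }(\delta,T]\times\T^2,\qquad\phi(\delta)=\|v(\delta)\|_{L^2_z}^2.
\]
The source is Lipschitz on $[\delta,T]\times\T^2$, so $\phi$ is a classical solution. As $\phi$ does not depend on $z$, it also satisfies $\cL_0\phi=2mg$. The maximum principle gives $\Theta\le\phi$. Thus, for $\delta<\tau\le T$ and all $(x_0,z)$,
\[
e^{-2}|\psi(\tau,x_0,z)|^2\le\int K(\delta)|v(\delta)|^2+2\int_\delta^\tau m(s)\Bigl(\int Kg\Bigr)ds.
\]
For fixed $\tau$, the first term tends to zero with $\delta$, because $v(\delta)\to0$ in $L^2$. By \eqref{Kg}, we conclude that
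\begin{equation}\label{ode}
I'(\tau)=m(\tau)^2\le\kappa\,\tau^{-\frac12}I(\tau)^{\frac12},\qquad\kappa=C\eta Y.
\end{equation}
For $\varepsilon>0$ this gives $(\sqrt{I+\varepsilon})'\le\kappa/(2\sqrt\tau)$. Hence $I(\tau)^{\frac12}\le\kappa\sqrt\tau$. Inserting this in \eqref{ode}, we obtain $m\le\kappa$.
\end{proof}

\begin{lem}\label{lem-weight}
For $0<\tau\le T$ and $x_0\in\R^2$,
\[
\int_0^\tau\!\!\int K|u|^2|\na\psi|^2\lesssim\tau^{-\frac12}\eta^4Y^2.
\]
\end{lem}

\begin{proof}
{\bf Step 1.} The inequality for $F=|u|^2|\psi|^2$.

Let $P=\Pi(u\otimes u)$. By \eqref{PE2}, $\cL|u|^2\le-2u\cdot(\cC u+\na_xP)$. We also have
\[
\cL F=|u|^2\cL|\psi|^2+|\psi|^2\cL|u|^2-2\na|u|^2\cdot\na|\psi|^2,
\]
and the last term is at most $\frac12|u|^2|\na\psi|^2+32|\psi|^2|\na u|^2$. Hence \eqref{sub} gives
\begin{equation}\label{LF}
\begin{split}
\cL F+\tfrac12|u|^2|\na\psi|^2\le{}&CX^2\bigl(|\na u|^2+b^2|u|^2+|\cC u|^2\bigr)\\
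&+2Xg|u|^2-2|\psi|^2u\cdot\na_xP.
\end{split}
\end{equation}

\noindent
{\bf Step 2.} The estimate of the pressure term.

By Lemma \ref{lem-press}, at each time there is a constant $c$ such that
\[
\int(K+r|\na_xK|)|P-c|^2\lesssim b^2[u]_r^2.
\]
Integrating by parts in $x$, we obtain
\begin{align*}
-2\int K|\psi|^2u\cdot\na_xP&=2\int(P-c)\dv_x\bigl(K|\psi|^2u\bigr)\\
&\le C\int|P-c|\bigl(XK|u||\na\psi|+X^2K|\na u|+X^2|\na_xK||u|\bigr)\\
&\le\frac14\int K|u|^2|\na\psi|^2+CX^2\Bigl(\int K|\na u|^2+\Bigl(b^2+\frac br\Bigr)[u]_r^2\Bigr).
\end{align*}

\noindent
{\bf Step 3.} Integration in time.

The flux term in \eqref{KF} is at most $CX^2\frac br[u]_r^2$. Since $g$ does not depend on $z$,
\[
\int Kg|u|^2\le\|u\|_{L^\infty_xL^2_z}^2\int Kg.
\]
Therefore \eqref{KF}, \eqref{LF} and Step 2 imply
\begin{align*}
\frac d{ds}\int KF+\frac14\int K|u|^2|\na\psi|^2\le{}&CX^2\Bigl(\int K|\na u|^2+\Bigl(b^2+\frac br\Bigr)[u]_r^2\Bigr)\\
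&+2X\|u\|_{L^\infty_xL^2_z}^2\int Kg.
\end{align*}
At every time in $(0,\tau)$ we have $0\le\int KF\lesssim X^2\cN_\tau(u)^2$. We integrate over $(\delta,\tau-\delta)$, use \eqref{beta} and \eqref{Kg}, and let $\delta\to0$:
\begin{align*}
\int_0^\tau\!\!\int K|u|^2|\na\psi|^2&\lesssim X^2\cN_\tau(u)^2+X\|u\|^2_{L^4(0,T;L^\infty_xL^2_z)}\tau^{-\frac12}\eta Y\\
&\le\tau^{-\frac12}\bigl(\eta^2X^2+\eta^3XY\bigr).
\end{align*}
The result now follows from Lemma \ref{lem-max}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We apply Lemma \ref{lem-col} to \eqref{v1}, with drift $\bu'$, $H=-v\otimes u$ and $J=-\omega u$. We have $v(0)=0$ and $|\omega|\le\sqrt2\,|\na\psi|$. So Lemma \ref{lem-weight} gives
\[
\cN_\tau(v)^2\lesssim\sup_{x_0}\int_0^\tau\!\!\int K|u|^2|\na\psi|^2\lesssim\tau^{-\frac12}\eta^4Y^2\qquad\text{for }0<\tau\le T.
\]
That is, $Y^2\le C\eta^4Y^2$, where $C$ depends only on $f$. We choose $T$ so small that $C\eta^4<1$. As $Y$ is finite, $Y=0$, and $u=u'$ on $[0,T]$. Since $u(T)\in H^1$, Lemma \ref{lem-ws} gives $u=u'$ for all later times.

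For the last assertion of (ii), note that $L^4(\Omega)\subset L^{3,2}\cap L^4_xL^2_z$. The Sobolev and Minkowski inequalities give $H^{\frac12}(\Omega)\subset L^{3,2}$ and $H^{\frac12}(\Omega)\subset L^2_zL^4_x\subset L^4_xL^2_z$.

Finally, let $u^n$ be as in the statement, with data $u^n_0$, and let $T>0$ be arbitrary. By \eqref{energy} and \eqref{PE2}, $u^n$ is bounded in $\cE_T$ and $\p_tu^n$ is bounded in $L^2(0,T;(H^3)')$. Along a subsequence, $u^n$ converges weakly in $L^2(0,T;H^1)$, strongly in $L^2((0,T)\times\Omega)$, and in $C_{\rm w}([0,T];L^2)$. Writing the transport term as $\dv(\bu^n\otimes u^n)$ and using a diagonal argument in $T$, we see that the limit is a weak solution with datum $u_0$. By uniqueness it is $u$, and the whole sequence converges.

If $t_n\to t$ in $[0,T]$, the pair $\bigl(u^n(t_n),\sqrt2\,\mathbf 1_{(0,t_n)}\na u^n\bigr)$ converges weakly to $\bigl(u(t),\sqrt2\,\mathbf 1_{(0,t)}\na u\bigr)$ in $L^2(\Omega)\times L^2((0,T)\times\Omega)$. By \eqref{energy}, its norm is $\|u_0^n\|_{L^2}$, which tends to the norm of the limit. So the convergence is strong. This gives the convergence in $C([0,T];L^2)\cap L^2(0,T;H^1)$.
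\end{proof}

\appendix
\section{Auxiliary inequalities and known results}

Let $U\in H^1(\Omega)$. The function $\|U\|_{L^2_z}$ has horizontal gradient bounded by $\|\na U\|_{L^2_z}$. Ladyzhenskaya's inequality on $\T^2$ and the embedding $H^1(0,1)\subset L^\infty(0,1)$ give
\begin{equation}\label{A1}
\|U\|_{L^4_xL^2_z}^2\lesssim\|U\|_{L^2}\|U\|_{H^1},\qquad
\Bigl\|\Bigl(U,\int_0^z\dv_xU\,dz'\Bigr)\Bigr\|_{L^2_xL^\infty_z}\lesssim\|U\|_{H^1}.
\end{equation}
If $U$ is two-dimensional, Agmon's inequality on $\T$ gives
\begin{equation}\label{A2}
\|U\|_{L^\infty_xL^2_z}^2\lesssim\|U\|_{L^2}\|U\|_{H^1}.
\end{equation}
We also use Nash's inequality, with $d=3$ in general and $d=2$ for two-dimensional functions:
\begin{equation}\label{Nash}
\|W\|_{L^2}^{2+\frac4d}\lesssim\|W\|_{H^1}^2\|W\|_{L^1}^{\frac4d}.
\end{equation}

On a space of measure one, let $g^*(\sigma)=\inf\{\lambda\ge0:|\{|g|>\lambda\}|\le\sigma\}$. The Lorentz space $L^{d,2}$ is defined by the finiteness of
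\[
\|g\|_{L^{d,2}}^2=\int_0^1\bigl(\sigma^{\frac1d}g^*(\sigma)\bigr)^2\frac{d\sigma}\sigma.
\]
For $d\ge2$ it is contained in $L^d$. The following decomposition is classical.

\begin{lem}\label{lem-Lor}
Let $d\in\{2,3\}$ and $g\in L^{d,2}$. Then $g=\sum_{j\ge0}a_j$ in $L^2$, where
\[
\|a_j\|_{L^p}\le c_j2^{j\left(1-\frac dp\right)}\quad\text{for }1\le p\le\infty,\qquad\|(c_j)\|_{\ell^2}\lesssim\|g\|_{L^{d,2}}.
\]
\end{lem}

\begin{proof}
Let $\lambda_j=g^*(2^{-dj})$, so that $\lambda_0=0$ and $|\{|g|>\lambda_j\}|\le2^{-dj}$. Take $a_j=g\,\mathbf 1_{\{\lambda_j<|g|\le\lambda_{j+1}\}}$ and $c_j=2^{-j}\lambda_{j+1}$. The decomposition and the $L^p$ bounds are immediate. The bound on $(c_j)$ holds because $c_j\le4\sigma^{\frac1d}g^*(\sigma)$ for $2^{-d(j+2)}<\sigma<2^{-d(j+1)}$.
\end{proof}

\begin{lem}\label{lem-press}
Let $r$ and $K$ be as in \eqref{K}. Then
\begin{equation}\label{Gauss}
\sup_{x_0}\int(K+r|\na_xK|)|U|^2\lesssim[U]_r^2\lesssim\sup_{x_0}\int K|U|^2.
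\end{equation}
Moreover, for every smooth matrix field $A$ on $\overline\Omega$ and every $x_0$, there is a constant $c$ such that
\[
\int(K+r|\na_xK|)|\Pi(A)-c|^2\lesssim[A]_r^2.
\]
\end{lem}

\begin{proof}
The first inequality in \eqref{Gauss} follows by covering $\R^2$ with squares of side $r$. The second holds because $K\gtrsim r^{-2}$ on $D(x_0,r)$. A covering also shows that $[A]_R\lesssim[A]_r$ for $R\ge r$.

Write $\Pi(A)=P^\sharp+P^\flat$, where
\[
P^\sharp=\int_0^{r^2}\p_i\p_je^{\sigma\Delta_x}\bar A_{ij}\,d\sigma,\qquad
P^\flat=\int_{r^2}^\infty\p_i\p_je^{\sigma\Delta_x}\bar A_{ij}\,d\sigma.
\]
The operator defining $P^\sharp$ has symbol $-\xi_i\xi_j|\xi|^{-2}(1-e^{-r^2|\xi|^2})$, so it is bounded on $L^2(\R^2)$ uniformly in $r$. For $|x|\ge r$ its kernel is bounded by $Cr^{-2}e^{-|x|^2/(8r^2)}$. To estimate $P^\sharp$ on a disc $D(y,r)$, we use the first fact for $\bar A\,\mathbf 1_{D(y,2r)}$ and the second for the rest of $\bar A$. This gives $[P^\sharp]_r\lesssim[A]_r$. Next,
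\[
\|\na_xP^\flat\|_{L^\infty}\lesssim\int_{r^2}^\infty\sigma^{-\frac32}[A]_{\sqrt\sigma}\,d\sigma\lesssim r^{-1}[A]_r.
\]
With $c=P^\flat(x_0)$ we get $|P^\flat-c|\lesssim r^{-1}|x-x_0|\,[A]_r$. The conclusion follows from \eqref{Gauss} and the Gaussian decay of $K$.
\end{proof}

Finally we state the existence results used above. Part (a) goes back to \cite{LTW}. It is proved by the Galerkin method, which preserves two-dimensionality. Part (b) is the theorem of Cao and Titi \cite{CT}. For the present periodic setting and for the smoothness we refer to \cite{LT,PTZ,PW}.

\begin{thm}\label{thm-known}
{\rm (a)} For every $u_0\in\cH$, the system \eqref{PE} has a weak solution. It can be chosen two-dimensional if $u_0$ is.

{\rm (b)} For every $u_0\in\cH\cap H^1$, the system \eqref{PE} has a solution in $C([0,\infty);H^1)\cap L^2_{\rm loc}([0,\infty);H^2)$. Its even extension in $z$ is $C^\infty$ for $t>0$.
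\end{thm}

\end{document}
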